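\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\ou}{\overline{u}}
\newcommand{\uu}{\underline{u}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\divo}{\operatorname{div}}
\newcommand{\vertx}{\operatorname{vert}}
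\newcommand{\interior}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\hls}{\operatorname{lim\,sup}^*}
\newcommand{\hli}{\operatorname{lim\,inf}_*}
\newcommand{\parahead}[1]{\bigskip\noindent\textbf{#1.}}

\begin{document}

\title{Fully nonlinear crystalline curvature flows\\ and total variation flows in $\Rn$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the motion of a hypersurface by an arbitrary continuous monotone function of its crystalline principal curvatures, in every dimension and past singularities. We treat the corresponding fully nonlinear total variation flow as well. These equations involve no subdifferential, and the speed of a facet is defined by a cell problem instead. We prove a comparison principle, global existence, and the convergence of the flows with smoothed anisotropies. The limit in general depends on how the anisotropy was smoothed: among uniformly elliptic $C^2$ speeds, it is independent of the choice of a weighted $\ell^m$ smoothing exactly when the speed is a function of the mean curvature.
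\end{abstract}

\section{Introduction}

This paper concerns very singular parabolic equations whose singular part is not the variation of an energy. Let $W:\Rn\to\R$ be an \emph{anisotropy}, that is, a convex, positively one-homogeneous function that is positive away from the origin. It is the support function of its \emph{Wulff shape} $K=\partial W(0)$. If $W$ is $C^2$ away from the origin, a hypersurface with outer unit normal $\nu$ has \emph{anisotropic principal curvatures} $\kappa_1\le\dots\le\kappa_{n-1}$, the eigenvalues of the tangential derivative of the Cahn--Hoffman field $\nabla W(\nu)$. Consider the motion with outer normal velocity
\begin{equation}\label{flow}
V=-f(\nu,\kappa_1,\dots,\kappa_{n-1}),
\end{equation}
where $f:S^{n-1}\times\R^{n-1}\to\R$ is continuous and nondecreasing in each $\kappa_i$. For such smooth $W$, the level set method produces a unique global flow for every $f$ \cite{CGG,ES,IS,G06}.

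If $W$ is \emph{crystalline}, that is, if $K$ is a polytope, then the curvatures become nonlocal on the flat parts of the surface. A level set theory is available when $f$ depends on the curvatures only through $\kappa_1+\dots+\kappa_{n-1}$. In higher dimensions it began with the work of M.-H.~Giga, Y.~Giga and Po\v{z}\'ar \cite{GGP} on the model equation
\begin{equation}\label{ggp}
u_t=g\bigl(\nabla u,\divo(\nabla u/|\nabla u|)\bigr).
\end{equation}
Although \eqref{ggp} is not of divergence form, its singular term is, and that term is evaluated as the minimal section of the subdifferential of the total variation. This procedure determines only the divergence of a Cahn--Hoffman field. It gives no meaning to the smallest principal curvature $\kappa_1$, to the Gauss curvature $\prod(\kappa_i)_+$, or even to a uniformly elliptic speed like $\sum(\kappa_i+\arctan\kappa_i)$.

Our aim is to remove this remaining variational assumption. For a symmetric matrix $X$ and a nonnegative symmetric matrix $a$, let $\kk(a,X)=(k_1,\dots,k_n)$ be the eigenvalues of $aX$, or equivalently of $a^{1/2}Xa^{1/2}$, in increasing order. We study
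\begin{equation}\label{eq}
u_t=F\bigl(\nabla u,\kk(\nabla^2W(\nabla u),\nabla^2u)\bigr)\quad\text{in }\Rn\times(0,\infty),\qquad u|_{t=0}=u_0,
\end{equation}
where $F:\Rn\times\Rn\to\R$ is continuous and nondecreasing in each $k_i$. Formally the $k_i$ are the eigenvalues of the Jacobian matrix of $\nabla W(\nabla u)$. We consider two cases.
\begin{itemize}
\item[(C)] \emph{Crystalline flow.} The Wulff shape is a polytope, $n\ge2$, $F(0,\cdot)=0$, and
\[
F(p,\kk)=|p|\,f(p/|p|,\kappa_1,\dots,\kappa_{n-1}),\qquad \kappa_i=\min(k_i,0)+\max(k_{i+1},0).
\]
The last formula deletes one zero from an ordered list containing a zero. Thus \eqref{eq} is the level set equation of \eqref{flow}.
\item[(T)] \emph{Total variation flow.} The anisotropy is $C^2$ away from the origin, for instance $W(p)=|p|$, and $F$ is arbitrary. Subtracting $F(0,0)t$ from $u$, we assume $F(0,0)=0$.
\end{itemize}

A notion of solution should capture the limit of the regularized problems
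\begin{equation}\label{approx}
u_t=F\bigl(\nabla u,\kk(A_\e(\nabla u),\nabla^2u)\bigr),\qquad A_\e=\nabla^2W_\e,\qquad W_\e\to W.
\end{equation}
In case (T) one may take $W_\e(p)=(|p|^2+\e^2)^{1/2}$ if $W=|\cdot|$, or a mollification of $W$ in general. In case (C) one may take a homogeneous mollification of $W$, or the weighted $\ell^m$ smoothing
\begin{equation}\label{power}
W_\e(p)=\Bigl(\sum_{z\in\vertx K}c_z\,(z\cdot p)_+^m\Bigr)^{1/m},\qquad m=1/\e,\quad c_z>0,
\end{equation}
where $\vertx K$ is the set of vertices. Each of these families has a blow-up limit at scale $\e$ around the singularities of $W$. We call this limit the \emph{profile} of the smoothing; see Definitions~\ref{def:profile} and~\ref{def:smoothing}.

\parahead{Main results}
We write $C_0(\Rn)$ for the continuous functions that vanish at infinity. Viscosity solutions are introduced in Definition~\ref{def:solution}, which involves only $W$, $F$ and the profile.

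\begin{theorem}[Main theorem]\label{th:main}
Assume \textup{(C)} or \textup{(T)}, and let $W_\e$ be a smoothing of $W$ with a given profile. For every $c\in\R$ and $u_0\in c+C_0(\Rn)$, problem \eqref{eq} has a unique viscosity solution $u\in C([0,\infty);c+C_0(\Rn))$. The solutions $u_\e$ of \eqref{approx} with initial data $u_0$ converge to $u$ locally uniformly as $\e\to0$.

The solution operator preserves order, is nonexpansive in the supremum norm, and preserves every modulus of continuity. In case \textup{(C)} it commutes with composition by continuous nondecreasing functions.
\end{theorem}

By the usual argument \cite[Chapter~4]{G06}, in case (C) with $c>0$ the sets $\{u(\cdot,t)<0\}$ depend only on $\{u_0<0\}$. Hence \eqref{flow} has a unique global level set flow with the given profile, starting from any bounded open set. No convexity of the set is required, and no concavity, homogeneity, growth or strict monotonicity of $f$.

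The known crystalline flows do not depend on the smoothing. Our second theorem shows that among uniformly elliptic laws this property characterizes them.

\begin{theorem}[Dependence on the smoothing]\label{th:rigid}
Let $n\ge3$, and let $f=f(\kappa)\in C^2(\R^{n-1})$ be symmetric, with $0<\partial_if\le C\,\partial_jf$ for all $i,j$. The following are equivalent.
\begin{enumerate}
\item[\textup{(a)}] $f$ is a function of $\kappa_1+\dots+\kappa_{n-1}$.
\item[\textup{(b)}] For every polytope $K$, the flow obtained from \eqref{power} does not depend on the weights $c_z$.
\item[\textup{(c)}] For $K=[-1,1]^n$ and $c_z=1+sz_1z_2$, this flow does not depend on $s\in(-1,1)$.
\end{enumerate}
\end{theorem}

The norms in (c) are within $O(\e)$ of one another. If (a) fails, then alternating between two values of $s$ gives anisotropies that converge to the $\ell^1$ norm while their flows do not converge. Thus the convergence $W_\e\to W$ alone would not suffice in Theorem~\ref{th:main}.

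\parahead{Viscosity solutions}
On a facet we expect $u_\e\approx\lambda t+\e\psi(x)$. Then $\psi$ solves a degenerate elliptic equation with right-hand side $\lambda$, and becomes vertical at the edge of the facet. We use this \emph{cell problem} to define the nonlocal speed. The monotonicity needed for the comparison principle then follows from the classical maximum principle.

The difficulty lies in the stability. The rescaled functions $u_\e/\e$ need not be bounded from either side, so their limit may take only the values $\pm\infty$, and no integration by parts is available. Our main tool is an avoidance principle for such limits (Theorem~\ref{th:avoid}). We prove it by induction over the faces of the Wulff shape. A convolution with a cone forces the gradient of a subsolution to infinity in a prescribed direction, and there the equation decouples into equations on slices parallel to a smaller face. An obstacle problem then converts the avoidance principle into the existence of exact correctors (Proposition~\ref{pr:corrector}).

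We do not treat spatially dependent speeds, periodic data, or closed surfaces for Wulff shapes, such as cylinders, that have both flat and curved parts.

\parahead{Literature overview}
The polygonal approach to crystalline motion is due to Angenent and Gurtin \cite{AG} and Taylor \cite{T}. Ushijima and Yagisita \cite{UY} used it to define a crystalline Gauss curvature flow of convex polyhedra. It does not extend to general surfaces, because facets may break or bend \cite{BNP}.

The distance function approach of Chambolle, Morini, Novaga and Ponsiglione \cite{CMP,CMNP1,CMNP2} covers arbitrary norms and forcing terms, for speeds that are affine in the mean curvature. The viscosity approach was developed for curves in \cite{GG98,GG01} and for total variation flows in \cite{GGP,GGP2}. Giga and Po\v{z}\'ar \cite{GP16,GP18,GP20} extended it to nonlinear functions of the crystalline mean curvature in all dimensions. Their work is the closest to ours. As the survey \cite{GP22} explains, both approaches rest on the total variation energy. For fully nonlinear flows with smooth anisotropies, see for example \cite{ALWX,WX}.

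Several of our tools have earlier sources. The flattening of contact points by an extra shift parameter comes from \cite{GG98,GGP,GP16}, and barriers built from Legendre transforms were used in \cite{GGP,GGP2,GP16}. The cell problem generalizes Giusti's extremal problem for prescribed mean curvature \cite{Giusti}, and resembles the ergodic problem of Lasry and Lions \cite{LL}. Limits with infinite values go back to Miranda \cite{M}. The use of correctors follows homogenization theory \cite{E}, where obstacle problems were used to identify effective operators by Caffarelli, Souganidis and Wang \cite{CSW}.

\parahead{Outline of the paper}
Section~\ref{sec:nonlocal} defines the nonlocal speed and proves the avoidance principle. Viscosity solutions are defined in Section~\ref{sec:visc} and compared in Section~\ref{sec:comp}. Theorem~\ref{th:main} is proved in Section~\ref{sec:exist}, and Theorem~\ref{th:rigid} in Section~\ref{sec:rigid}.

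\section{Nonlocal speed}\label{sec:nonlocal}

We write $\mathcal S^n_+$ for the nonnegative symmetric matrices, $|\cdot|$ for the operator norm, and $\one=(1,\dots,1)$. Inequalities between vectors are componentwise. The map $\kk$ is continuous and nondecreasing in $X$, and $\kk(ta,X)=\kk(a,tX)$ for $t>0$. If $\pi$ is an orthogonal projection and $Y=\pi Y\pi$, then $|a^{1/2}Ya^{1/2}|\le|\pi a\pi||Y|$, and hence
\begin{equation}\label{weyl}
\kk(a,X+Y)\le\kk(a,X)+|\pi a\pi|\,|Y|\,\one .
\end{equation}
We use the semijets $J^{2,\pm}$, the half-relaxed limits $\hls$ and $\hli$, and the theorem on sums \cite[Theorem~3.2]{CIL}. The substitution $u(x)\mapsto-u(-x)$ exchanges subsolutions and supersolutions, keeps $W$ and $W_\e$, and replaces $F$ by a function of the same type. We therefore often argue for subsolutions only.

\subsection{Smoothings and their profiles}

The sets $\partial W(p)$ are the \emph{faces} of $K$. For a face $Q$, let $\TT_Q$ be the linear span of $Q-Q$, let $\pi_Q$ be the orthogonal projection onto it, and let $\pi_Q^\perp=I-\pi_Q$. We abbreviate $\TT_p=\TT_{\partial W(p)}$, and note that $p\perp\TT_p$. A slope $p$ is \emph{regular} if $\TT_p=\{0\}$, and \emph{singular} otherwise. Near a regular slope $W$ is $C^2$. In case (T) the only singular slope is $0$.

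In case (C), the \emph{gap} between faces $R\subsetneq Q$ is
\[
g_{Q,R}(q)=\max_{z\in\vertx R}z\cdot q-\max_{z\in\vertx Q\setminus R}z\cdot q .
\]
It depends only on $\pi_Qq$.

\begin{definition}\label{def:profile}
In case (C), a \emph{profile} is a family of continuous maps $a_Q:\Rn\to\mathcal S^n_+$, one for each face $Q\ne K$, with $a_Q(q)=\pi_Qa_Q(\pi_Qq)\pi_Q$. We require that
\begin{equation}\label{compat}
a_Q(q)-a_R(q)\to0\quad\text{as }g_{Q,R}(q)\to+\infty,\qquad R\subsetneq Q,
\end{equation}
and that, for some constant $C$ and all $q$, the matrix $a=a_Q(q)$ satisfies
\begin{equation}\label{decayC}
|\pi_R^\perp a\pi_R^\perp|\le C\,g_{Q,R}(q)^{-2}\quad\text{for all faces $R\subsetneq Q$ with }g_{Q,R}(q)>0.
\end{equation}
In case (T), a profile is a single continuous map $a_K:\Rn\to\mathcal S^n_+$ such that $|q|\,|a_K(q)-\nabla^2W(q)|\to0$ as $|q|\to\infty$, and such that $a=a_K(q)$ satisfies
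\begin{equation}\label{decayT}
q\cdot aq\le C .
\end{equation}
\end{definition}

\begin{definition}\label{def:smoothing}
Let $W_\e$ be convex functions converging to $W$ locally uniformly, and let $A_\e=\nabla^2W_\e$. They form a \emph{smoothing} with a given profile if the following holds.

In case (C), each $W_\e$ is an anisotropy of class $C^2(\Rn\setminus\{0\})$. For each $p_0\ne0$ and $Q=\partial W(p_0)$ there are $\tau,C>0$ such that
\begin{gather}
\tau\e A_\e(p)-a_Q\bigl(p/(\tau\e)\bigr)\to0\quad\text{as }(\e,p)\to(0,p_0),\label{S1}\\
|\pi_R^\perp A_\e(p)\pi_R^\perp|\le C\e\,g_{K,R}(p)^{-2}\label{S2}
\end{gather}
for all $(\e,p)$ near $(0,p_0)$ and all faces $R\subset Q$, including $R=Q$, with $g_{K,R}(p)>0$.

In case (T), $W_\e\in C^2(\Rn)$ and $A_\e\to\nabla^2W$ locally uniformly in $\Rn\setminus\{0\}$. Moreover, as $(\e,p)\to(0,0)$,
\begin{equation}\label{ST}
(\e+|p|)\,|A_\e(p)-\e^{-1}a_K(p/\e)|\to0,\qquad p\cdot A_\e(p)p=O(\e).
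\end{equation}
In this case we set $\tau=1$.
\end{definition}

\begin{example}\label{ex:power}
The family \eqref{power} is a smoothing with $\tau=W(p_0)$ and profile
\[
a_Q=\nabla^2\Phi_Q,\qquad\Phi_Q(q)=\log\sum_{z\in\vertx Q}c_ze^{z\cdot q}.
\]
Indeed, $a_Q(q)$ is the covariance matrix of the vertices of $Q$ with probabilities proportional to $c_ze^{z\cdot q}$. The vertices outside $R$ have probability $O(e^{-g_{Q,R}(q)})$, which gives \eqref{compat} and \eqref{decayC}.

Put $r_z=(z\cdot p)_+/W(p)\in[0,1]$. Differentiation shows that $A_\e(p)$ is $(m-1)W_\e(p)/W(p)^2$ times the covariance of the vectors $z/r_z$ with probabilities proportional to $c_zr_z^m$. Since $r^{m-2}(1-r)^2\le Cm^{-2}$ on $[0,1]$, the mean square of $z/r_z-z$ is $O(\e^2)$. As $(\e,p)\to(0,p_0)$, we have
\[
r_z^m-\exp\bigl((z\cdot p-W(p))/(\tau\e)\bigr)\to0,
\]
and both terms tend to $0$ if $z\notin Q$. This gives \eqref{S1}. If $\xi\perp\TT_R$ is a unit vector, then $\xi\cdot z$ is constant on $R$. The variance of $\xi\cdot z/r_z$ is therefore at most $Ce^{-mg_{K,R}(p)/W(p)}+C\e^2$, which gives \eqref{S2}.
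\end{example}

\begin{example}\label{ex:conv}
Let $\rho$ be an even smooth probability density supported in the unit ball. In case (C), the homogeneous mollification \cite{S}
\[
W_\e(p)=\int W(p+\e|p|y)\rho(y)\,dy
\]
is a smoothing with $\tau=|p_0|$. Its profile is $a_Q=\nabla^2\Phi_Q$, where $\Phi_Q=h_Q*\rho$ and $h_Q$ is the support function of $Q$.

Convexity of $W_\e$ holds because $\int W(p+ty)\rho(y)\,dy$ is convex in $(p,t)$ and even in $t$. The maps $a_Q$ are bounded, and $a_Q=a_R$ where $g_{Q,R}>\diam K$, so they form a profile. By homogeneity of $h_R$,
\[
E(q):=\Phi_R(q)-q\cdot\nabla\Phi_R(q)=\int\nabla h_R(q+y)\cdot y\,\rho(y)\,dy,
\]
and $q\cdot\nabla E(q)=-\int y\cdot\nabla^2h_R(q+y)y\,\rho(y)\,dy$ in the sense of distributions. Since $\nabla h_R$ is bounded, so are $E$, all its derivatives, and $q\cdot\nabla E$. Hence $a_R(q)q$, $q\cdot a_R(q)q$ and $(q\cdot\nabla)a_R(q)$ are bounded.

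Let $t=\e|p|$ and $q=p/t$. If $g_{K,R}(p)>t\diam K$, or if $R=K$, then $W_\e=t\Phi_R(q)$ near $p$, and
\[
A_\e=t^{-1}B^{\mathsf T}a_R(q)B+E(q)\nabla^2t,\qquad B=I-q\otimes\nabla t .
\]
Thus $A_\e=t^{-1}a_R(q)+O(1)$ and $\pi_R^\perp A_\e\pi_R^\perp=O(\e)$. Together with the bound on $(q\cdot\nabla)a_R$, and the bound $A_\e=O(1/\e)$ for small gaps, this gives \eqref{S1} and \eqref{S2}.

In case (T), the same bounds show that $\e\Phi_K(p/\e)$ is a smoothing with profile $\nabla^2\Phi_K$. For $W=|\cdot|$, direct differentiation shows that $(|p|^2+\e^2)^{1/2}$ is a smoothing with profile $\nabla^2(1+|q|^2)^{1/2}$. So is the regularization $(|p|^2+\e^2)^{1/2}+\e|p|^2$ of \cite{GGP}.
\end{example}

\subsection{The cell problem}

For the rest of this section we fix a profile and a singular slope $p$, with $p\ne0$ in case (C). Let $Q=\partial W(p)$. Sets and functions live in $\TT_Q$, and their topology is that of $\TT_Q$. Hessians are extended by zero to $\Rn$. The operator of the cell problem is
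\[
G[\psi]=F\bigl(p,\kk(a_Q(\nabla\psi),\nabla^2\psi)\bigr).
\]
Let $\Omega\subset\TT_Q$ be open. A \emph{lower $\lambda$-corrector} in $\Omega$ is an upper semicontinuous $w:\Omega\to[-\infty,\infty)$ that satisfies $G[w]\ge\lambda$ in the viscosity sense wherever it is finite. An \emph{upper $\mu$-corrector} is a lower semicontinuous $v:\Omega\to(-\infty,\infty]$ with $G[v]\le\mu$ wherever it is finite. The \emph{support} of a corrector is the closure in $\Omega$ of the set where it is finite.

\begin{lemma}\label{le:classical}
If the supports of a lower $\lambda$-corrector $w$ and an upper $\mu$-corrector $v$ in $\Omega$ have a nonempty compact intersection, then $\lambda\le\mu$.
\end{lemma}

\begin{proof}
Let $N\Subset\Omega$ be an open neighborhood of the intersection. Take $x_1,y_1$ close to a point of the intersection, with $w(x_1)$ and $v(y_1)$ finite. Translate $v$ by the small vector $x_1-y_1$. Then $w-v$ is finite at $x_1\in N$, and by compactness it is still $-\infty$ on $\partial N$. For large $\alpha$, the maximum of $w(x)-v(y)-\alpha|x-y|^2$ over $\cl N\times\cl N$ is therefore finite and is attained in $N\times N$. The theorem on sums gives $q$ and $X\le Y$ with
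\[
\lambda\le F(p,\kk(a_Q(q),X))\le F(p,\kk(a_Q(q),Y))\le\mu .
\]
The infinite values are harmless, since $w$ and $-v$ can be truncated from below at a very negative level.
\end{proof}

\begin{definition}\label{def:speed}
Let $U$ be relatively closed in $\Omega$. Its \emph{lower nonlocal speed} $\Lambda_p^-(U,\Omega)\in[-\infty,\infty]$ is the supremum of the numbers $\lambda$ with the following property. For every open $D\Subset\Omega$ and every $r>0$, there is a lower $\lambda$-corrector in $D$ that is finite on $U\cap D$ and infinite where $\dist(\cdot,U)>r$. The \emph{upper nonlocal speed} $\Lambda_p^+(U,\Omega)$ is the infimum of the numbers $\mu$ for which the same holds with upper $\mu$-correctors. For the excluded slope $p=0$ in case (C), we set $\Lambda_0^\pm=0$.
\end{definition}

When $a_Q=\nabla^2\Phi_Q$ as in the examples, the field $\nabla\Phi_Q(\nabla\psi)$ takes values in $Q$ and plays the role of a Cahn--Hoffman field. The quantity $G[\psi]$ is $F$ evaluated on the eigenvalues of its Jacobian matrix.

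\begin{theorem}[Monotonicity]\label{th:mono}
If $U$ and $V$ are relatively closed in $\Omega$, and $U\cap V$ is nonempty and compact, then $\Lambda_p^-(U,\Omega)\le\Lambda_p^+(V,\Omega)$.
\end{theorem}

\begin{proof}
Choose open sets with $U\cap V\subset N\Subset D\Subset\Omega$. For small $r$, no point of $\cl D\setminus N$ is within distance $r$ of both $U$ and $V$. Lemma~\ref{le:classical} then applies to any two correctors in $D$ provided by Definition~\ref{def:speed}.
\end{proof}

\subsection{Avoidance principle}

We now extend Lemma~\ref{le:classical} to sequences of approximate correctors that satisfy no bounds at all. In case (C), we keep $p$ fixed but allow $Q$ to be any face contained in $\partial W(p)$. Lemma~\ref{le:classical} remains valid for such $Q$.

We call $a\in\mathcal S^n_+$ \emph{$(\eta,C)$-admissible at $q\in\TT_Q$} if
\begin{itemize}
\item in case (C), $|a-a_Q(q)|\le\eta$ and \eqref{decayC} holds;
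\item in case (T), $(1+|q|)|a-a_K(q)|\le\eta$ and \eqref{decayT} holds.
\end{itemize}

\begin{definition}\label{def:seq}
Upper semicontinuous functions $w_m:\Omega\to[-\infty,\infty)$ form a \emph{lower $\lambda$-sequence} if there are $C$ and positive $\eta_m\to0$ with the following property. Whenever $w_m(x)>-1/\eta_m$ and $(q,X)\in J^{2,+}w_m(x)$, we have
\begin{equation}\label{seq}
F\bigl(p',\kk(a,X)+\eta_m\one\bigr)\ge\lambda
\end{equation}
for some $p'$ with $|p'-p|\le\eta_m$ and some $a$ that is $(\eta_m,C)$-admissible at $q$. The \emph{support} of the sequence is the closure in $\Omega$ of $\{\hls w_m>-\infty\}$.

An \emph{upper $\mu$-sequence} $v_m$ is defined symmetrically, by requiring $F(p',\kk(a,X)-\eta_m\one)\le\mu$ for subjets at points where $v_m<1/\eta_m$. Its support is the closure of $\{\hli v_m<\infty\}$.
\end{definition}

Outside its support, a lower sequence tends to $-\infty$ locally uniformly. If we pass to a subsequence, or subtract constants that are bounded below, we obtain a lower $\lambda$-sequence whose support is contained in the original one.

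\begin{theorem}[Avoidance]\label{th:avoid}
Let $\lambda>\mu$, and let $A$ and $B$ be the supports of a lower $\lambda$-sequence $w_m$ and an upper $\mu$-sequence $v_m$ in an open set $\Omega\subset\TT_Q$. Then $A\cap B$ is either empty or noncompact.
\end{theorem}

The inductive step is the following statement about positive distances.

\begin{lemma}\label{le:distance}
Let $A,B$ be as in Theorem~\ref{th:avoid}. In case \textup{(C)}, assume that the theorem holds for all faces $R\subsetneq Q$. Let $N\Subset\Omega$ be open, and suppose that $A\cap\cl N$ and $B\cap\cl N$ are nonempty and disjoint. Then some pair of points realizing their distance does not lie in $N\times N$.
\end{lemma}

\begin{proof}
Suppose that all nearest pairs lie in $N\times N$. Fix one, $(x_0,y_0)$, and put $\zeta=x_0-y_0\ne0$. By a diagonal argument, choose $M_m\to\infty$ so slowly that
\begin{equation}\label{slow}
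\eta_mM_m\to0,\qquad \frac{w_m}{M_m}\to-\infty\ \text{ in }\Omega\setminus A,\qquad \frac{v_m}{M_m}\to+\infty\ \text{ in }\Omega\setminus B,
\end{equation}
the last two limits being locally uniform.

\medskip\noindent\textbf{Case (C).}
\emph{Step 1. Forcing the gradients into a cone.}
Let $\nu=\zeta/|\zeta|$, and let $R$ be the face of $Q$ on which $z\cdot\nu$ is maximal. Since $0\ne\nu\in\TT_Q$, we have $R\ne Q$. For $\theta\in(0,1)$ put
\[
\Gamma=\{h\in\TT_Q:h\cdot\nu\ge\theta|h|\},\qquad\Gamma^*=\{q\in\TT_Q:q\cdot h\ge0\text{ for all }h\in\Gamma\}.
\]
The cone $\Gamma^*$ shrinks to the ray through $\nu$ as $\theta\to0$. We can thus fix $\theta$ and $c>0$ such that $(z-z')\cdot q\ge c|q|$ for $q\in\Gamma^*$, $z\in\vertx R$ and $z'\in\vertx Q\setminus R$. It follows that
\begin{equation}\label{gaps}
g_{Q,R}(q)\ge c|q|,\qquad g_{Q,S}(q)=g_{R,S}(q)\qquad\text{for }q\in\Gamma^*\text{ and faces }S\subsetneq R.
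\end{equation}
Expanding the square also gives
\begin{equation}\label{closer}
|\zeta-h|<|\zeta|\qquad\text{for }h\in\Gamma,\quad0<|h|<2\theta|\zeta|.
\end{equation}

The set $Z=\{x\in A\cap\cl N:x-\zeta\in B\cap\cl N\}$ is compact, and both $Z$ and $Z-\zeta$ lie in $N$. Choose $\rho\in(0,\theta|\zeta|)$ so that their closed $2\rho$-neighborhoods lie in $N$, and let $\Gamma_\rho=\{h\in\Gamma:|h|\le\rho\}$. By \eqref{closer} and the minimality of $|\zeta|$, every $x\in Z$ satisfies
\begin{equation}\label{cap}
x-h\notin A,\qquad x-\zeta+h\notin B\qquad\text{for all }h\in\Gamma\text{ with }|h|=\rho .
\end{equation}
By compactness, \eqref{cap} holds on the closure of an open neighborhood $N_1$ of $Z$ that lies within distance $\rho$ of $Z$. For $x\in N_1$ define
\[
\tilde w_m(x)=\max_{h\in\Gamma_\rho}\,[w_m(x-h)+M_m\nu\cdot h],\qquad
\tilde v_m(x)=\min_{h\in\Gamma_\rho}\,[v_m(x-\zeta+h)-M_m\nu\cdot h].
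\]
Let $\tilde A$ and $\tilde B$ be their supports in $N_1$. Both contain $Z$, as $h=0$ is allowed. By \eqref{slow}, $\tilde A\subset A+\Gamma_\rho$ and $\tilde B\subset B+\zeta-\Gamma_\rho$. If $x$ lies in both, there are $h,h'\in\Gamma_\rho$ with $x-h\in A\cap N$ and $x-\zeta+h'\in B\cap N$. These two points differ by $\zeta-(h+h')$, so \eqref{closer} forces $h=h'=0$. Therefore
\begin{equation}\label{contact}
\tilde A\cap\tilde B=Z.
\end{equation}

Let $m$ be large, $\tilde w_m(x)>-M_m$ and $(q,X)\in J^{2,+}\tilde w_m(x)$. A maximizing $h$ satisfies $w_m(x-h)>-(1+\rho)M_m$. By \eqref{slow} and \eqref{cap}, we get $|h|<\rho$ and $w_m(x-h)>-1/\eta_m$. Since $(q,X)\in J^{2,+}w_m(x-h)$, inequality \eqref{seq} holds for $(q,X)$. For $k\in\Gamma$ and small $s>0$ we have $h+sk\in\Gamma_\rho$, and hence $\tilde w_m(x+sk)\ge\tilde w_m(x)+sM_m\nu\cdot k$. Thus $q-M_m\nu\in\Gamma^*$. In particular,
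\begin{equation}\label{steep}
q\in\Gamma^*,\qquad|q|\ge M_m .
\end{equation}
In the same way, the subjets of $\tilde v_m$ at points where $\tilde v_m<M_m$ satisfy the inequality of an upper $\mu$-sequence, together with \eqref{steep}.

\emph{Step 2. Slicing.}
Let $\TT'=\TT_Q\cap\TT_R^\perp$. Choose a bounded open set $\Omega_1\subset\TT_R$ that contains the compact set $(Z-x_0)\cap\TT_R$ and satisfies $x_0+\cl{\Omega_1}\subset N_1$. For $x'\in\cl{\Omega_1}$ consider the disc $x_0+x'+\{y\in\TT':|y|\le\delta\}$. For small $\delta>0$ all these discs lie in $N_1$. By \eqref{contact} and compactness, we may also assume that no disc with $x'\in\partial\Omega_1$ meets both $\tilde A$ and $\tilde B$. The function $\chi(y)=(1-|y|^2/\delta^2)^{-1}$ on $\{y\in\TT':|y|<\delta\}$ satisfies
\begin{equation}\label{chi}
|\nabla^2\chi|\le C_\delta(1+|\nabla\chi|)^{3/2}.
\end{equation}
For $x'\in\Omega_1$ set
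\[
\hat w_m(x')=\max_y\,[\tilde w_m(x_0+x'+y)-\chi(y)],\qquad
\hat v_m(x')=\min_y\,[\tilde v_m(x_0+x'+y)+\chi(y)].
\]
The supports of both sequences contain $0$, because $x_0\in\tilde A\cap\tilde B$. If $x'$ lies in both supports, then its disc meets $\tilde A$ and $\tilde B$. The intersection of the supports is thus a nonempty compact subset of $\Omega_1$.

We claim that $\hat w_m$, for large $m$, is a lower $\lambda$-sequence for the face $R$. Let $\hat w_m(x')>-M_m$ and $(q',X')\in J^{2,+}\hat w_m(x')$, and let $y$ be a maximizer. Then
\[
(q,X)=\bigl(q'+\nabla\chi(y),\,X'+\nabla^2\chi(y)\bigr)\in J^{2,+}\tilde w_m(x_0+x'+y),
\]
and $\tilde w_m>-M_m$ at that point. By Step~1, \eqref{steep} holds, and \eqref{seq} holds with some admissible $a$. From \eqref{decayC}, \eqref{gaps} and \eqref{chi} we obtain
\[
|\pi_R^\perp a\pi_R^\perp|\,|\nabla^2\chi(y)|\le C'|q|^{-2}(1+|q|)^{3/2}\le C''M_m^{-1/2}.
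\]
By \eqref{weyl}, we may replace $X$ by $X'$ in \eqref{seq} at the cost of adding $C''M_m^{-1/2}$ to $\eta_m$. Since $g_{Q,R}(q)\ge cM_m$ and $\pi_Rq=q'$, condition \eqref{compat} shows that $|a-a_R(q')|\to0$ uniformly. Finally, the second relation in \eqref{gaps} turns \eqref{decayC} for $(Q,q)$ into \eqref{decayC} for $(R,q')$. This proves the claim.

Likewise $\hat v_m$ is an upper $\mu$-sequence for $R$. This contradicts Theorem~\ref{th:avoid} for $R$.

\medskip\noindent\textbf{Case (T).}
Let $\iota_A$ be $0$ on $A$ and $-\infty$ elsewhere. We claim that
\begin{equation}\label{geometric}
F\bigl(0,\kk(\nabla^2W(q),X)\bigr)\ge\lambda\qquad\text{for }x_1\in A,\quad(q,X)\in J^{2,+}\iota_A(x_1),\quad q\ne0.
\end{equation}
Let $\phi\in C^2$ have this jet at $x_1$, with $\phi(x_1)=0$ and $\phi>0$ at the other points of $A$ near $x_1$. Take a small closed ball $D$ centered at $x_1$ on which $\nabla\phi\ne0$, and $\delta>0$ such that $\phi>\delta$ on $A\cap\partial D$. Put $\beta_m(s)=M_ms+(\delta-s)^{-1}$.

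Since $x_1\in A$, the maximum of $w_m-\beta_m(\phi)$ over $D\cap\{\phi<\delta\}$ is at least $-CM_m$ along a subsequence. At a maximizer we then have $w_m\ge-C'M_m$. By \eqref{slow}, the maximizer is interior, and \eqref{seq} applies to the jet
\[
\bigl(\beta_m'\nabla\phi,\ \beta_m'\nabla^2\phi+\beta_m''\nabla\phi\otimes\nabla\phi\bigr).
\]
Here $\beta_m'\ge M_m$ and $\beta_m''\le2(\beta_m')^{3/2}$. By \eqref{weyl} and \eqref{decayT}, the rank-one term increases $\kk$ by at most $C\beta_m''/(\beta_m')^2\to0$. Also $\beta_m'a-\nabla^2W(\nabla\phi)\to0$. Letting $m\to\infty$ and then shrinking $D$ gives \eqref{geometric}.

The reverse inequality, with $\mu$, holds for the subjets of $-\iota_B$. The function $\iota_A(x)+\iota_B(y)-|x-y|^2$ has a local maximum at $(x_0,y_0)$. The theorem on sums, with $q=2\zeta\ne0$, gives $\lambda\le\mu$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:avoid}]
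In case (C) we use induction on $\dim Q$. If $\dim Q=0$ and $A=B=\{0\}$, then the jet $(0,0)$ gives $\lambda\le F(p,0)\le\mu$, which is impossible. In both cases we may therefore use Lemma~\ref{le:distance}.

Suppose that $A\cap B$ is nonempty and compact, and let $N\Subset\Omega$ be an open neighborhood of it. By compactness there is $r>0$ such that any $x\in A\cap\cl N$ and $y\in B\cap\cl N$ with $|x-y|\le r$ both lie in $N$. Let $A'\subset A$ and $B'\subset B$ be the supports of any lower $\lambda$-sequence and any upper $\mu$-sequence. Lemma~\ref{le:distance} shows that
\begin{equation}\label{dichotomy}
\dist(A'\cap\cl N,B'\cap\cl N)\le r\quad\Longrightarrow\quad A'\cap B'\ne\emptyset .
\end{equation}

Let $c_m$ be the maximum of $w_m$ over $\{x\in\cl N:\dist(x,B\cap\cl N)\le r\}$. This set is a neighborhood of $A\cap B$, so $c_m$ is bounded below along a subsequence. Along it, $w_m-c_m$ is a lower $\lambda$-sequence with support $A'\subset A$, and $w_m-c_m\le0$ near $A\cap B$. Limit points of the maximizers belong to $A'$. Hence $A'\cap B\ne\emptyset$ by \eqref{dichotomy}.

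Next let $c_m'$ be the minimum of $v_m$ over $\{y\in\cl N:\dist(y,A'\cap\cl N)\le r\}$. In the same way, a subsequence of $v_m-c_m'$ is an upper $\mu$-sequence that is nonnegative near $A'\cap B$, and its support $B'\subset B$ meets $A'$.

In a neighborhood of the nonempty compact set $A'\cap B'$ we now have
\[
w:=\hls(w_m-c_m)\le0\le\hli(v_m-c_m')=:v,
\]
each limit being taken along its own subsequence. By the standard stability of viscosity inequalities, $w$ is a lower $\lambda$-corrector and $v$ is an upper $\mu$-corrector in this neighborhood. Their supports intersect in $A'\cap B'$, which contradicts Lemma~\ref{le:classical}.
\end{proof}

\subsection{Existence of correctors}

We return to $Q=\partial W(p)$.

\begin{proposition}\label{pr:corrector}
Let $U$ be relatively closed in $\Omega$. Suppose that for each $x\in U$ there is a lower $\lambda$-sequence in $\Omega$ whose support $A$ satisfies $x\in A\subset U$. Then $\Lambda_p^-(U,\Omega)\ge\lambda$.
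\end{proposition}

\begin{proof}
Fix $\mu<\lambda$, an open set $D\Subset\Omega$ and $r>0$. We may assume $U\cap D\ne\emptyset$. For $L\in\mathbb N$, consider all upper semicontinuous $\psi:D\to[-L,0]$ that equal $-L$ where $\dist(\cdot,U)>r$ and satisfy $G[\psi]\ge\mu$ where $\psi>-L$. This class contains the constant $-L$, as well as the upper semicontinuous envelope of its supremum. It therefore has a largest element $\psi_L$.

Since $\max(\psi_{L+1},-L)$ belongs to the class, $\psi_L$ decreases in $L$. The limit is a lower $\mu$-corrector that equals $-\infty$ where $\dist(\cdot,U)>r$. It remains to show that $i_L=\inf_{U\cap D}\psi_L$ stays bounded.

Extend $\psi_L$ by $0$ outside $D$, and let $v_L$ be its lower semicontinuous envelope on $O=\{x\in\Omega:\dist(x,U)<r\}$. We claim that $G[v_L]\le\mu$ wherever $v_L<0$. Otherwise some $\phi\in C^2$ touches $v_L$ strictly from below at a point $x\in O$, with $\phi(x)<0$ and $G[\phi](x)>\mu$. Replace $\psi_L$ by $\max(\psi_L,\phi+\delta)$ in the intersection of $D$ with a small ball around $x$. For small $\delta>0$, the new function belongs to the class. There are points $x_j\to x$ with $\psi_L(x_j)\to v_L(x)<0$. For large $j$ they lie in $D$, and the new function exceeds $\psi_L$ there. This contradicts maximality.

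Suppose that $i_L\to-\infty$. By the claim, $v_L-i_L$ is an upper $\mu$-sequence in $O$. Its support $B$ lies in $\cl D$. It contains a point $x\in U\cap\cl D$, namely a limit of points of $U\cap D$ at which $\psi_L\le i_L+1$. Let $A$ be the support given by the hypothesis for this $x$. Then $A\cap B$ is a nonempty closed subset of the compact set $U\cap\cl D\subset O$. This contradicts Theorem~\ref{th:avoid} in $O$.
\end{proof}

\section{Viscosity solutions}\label{sec:visc}

Since $\Lambda_p^\pm$ are defined on arbitrary closed sets, we can evaluate them on the facets of the solution itself. No class of regular facets is needed. We fix a profile and an open set $\OO\subset\Rn$.

\begin{definition}[Viscosity solutions]\label{def:solution}
An upper semicontinuous function $u:\OO\times(0,T)\to\R$ is a \emph{viscosity subsolution} of \eqref{eq} if the following holds. Let $\vp\in C^2(\Rn\times(0,T))$, let $u-\vp$ have a local maximum equal to $0$ at $(\hat x,\hat t)$, and put $p=\nabla\vp(\hat x,\hat t)$.
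\begin{enumerate}
\item[(i)] (\emph{faceted test}) Suppose that $p$ is singular, and that $\vp$ is invariant under translations in $x$ by $\TT_p$. Let $\Omega\subset\TT_p$ be an open set containing $0$ such that $u\le\vp$ in a neighborhood of $(\hat x+\Omega)\times\{\hat t\}\subset\OO\times(0,T)$. Then
\[
\vp_t(\hat x,\hat t)\le\Lambda_p^-(U,\Omega),\qquad U=\{h\in\Omega:u(\hat x+h,\hat t)=u(\hat x,\hat t)\}.
\]
\item[(ii)] (\emph{conventional test}) If $p$ is regular, then
\[
\vp_t(\hat x,\hat t)\le F\bigl(p,\kk(\nabla^2W(p),\nabla^2\vp(\hat x,\hat t))\bigr).
\]
\end{enumerate}
\emph{Supersolutions} are lower semicontinuous functions that satisfy the same conditions with minima, the reverse inequalities, and $\Lambda_p^+$. A \emph{viscosity solution} is a function that is both.
\end{definition}

The set $U$ is relatively closed in $\Omega$, because $u$ is upper semicontinuous and $\vp(\cdot,\hat t)$ is constant on $\hat x+\Omega$.

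\section{Comparison principle}\label{sec:comp}

\begin{theorem}[Comparison]\label{th:comp}
Let $\OO$ be bounded, and let $u$ and $-v$ be bounded and upper semicontinuous on $\cl\OO\times[0,T)$. Suppose that $u$ is a subsolution and $v$ is a supersolution in $\OO\times(0,T)$. If $u\le v$ on the parabolic boundary, then $u\le v$.
\end{theorem}

\begin{proof}
Suppose not. Choose $\beta,\delta>0$ such that $u-v-2\beta/(T-t)\ge2\delta$ at some point. For $\alpha>0$ and $|\xi|^2<\delta/\alpha$, put
\begin{gather*}
S(t,s)=\alpha|t-s|^2+\frac\beta{T-t}+\frac\beta{T-s},\\
\ell(\xi)=\max_{x,t,y,s}\bigl[u(x,t)-v(y,s)-S(t,s)-\alpha|x-y-\xi|^2\bigr]\ge\delta .
\end{gather*}
At maximizers, $t$ and $s$ stay away from $T$, and $|x-y|+|t-s|=O(\alpha^{-1/2})$. By semicontinuity, we can fix $\alpha$ so large that all maximizers, for all these $\xi$, lie in $(\OO\times(0,T))^2$.

The function $\ell$ is semiconvex. Among its points of differentiability, choose $\xi_0$ for which $\dim\partial W(\nabla\ell(\xi_0))$ is smallest. Let $(\hat x,\hat t,\hat y,\hat s)$ be a maximizer for $\xi_0$. Then
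\[
p:=\nabla\ell(\xi_0)=2\alpha(\hat x-\hat y-\xi_0).
\]
We will show that $S_t\le-S_s$ at $(\hat t,\hat s)$. This is a contradiction, since $S_t+S_s>0$.

\medskip\noindent\emph{Case I: $p$ is singular.}
By semiconvexity, $\nabla\ell(\xi)\to p$ as $\xi\to\xi_0$ through points of differentiability. For such $\xi$ near $\xi_0$, the face $\partial W(\nabla\ell(\xi))$ is thus contained in $\partial W(p)$. By minimality of the dimension the two faces coincide, so $\nabla\ell(\xi)\perp\TT_p$. Since $\ell$ is locally Lipschitz, there is $r>0$ with
\begin{equation}\label{constancy}
\ell(\xi_0+h)=\ell(\xi_0)\qquad\text{for }h\in\TT_p,\ |h|<r .
\end{equation}
Consider the compact set
\[
Z=\bigl\{k\in\TT_p:\ \hat x+k,\,\hat y+k\in\cl\OO,\ \ u(\hat x+k,\hat t)\ge u(\hat x,\hat t),\ \ v(\hat y+k,\hat s)\le v(\hat y,\hat s)\bigr\},
\]
which contains $0$. Every $k\in Z$ gives another maximizer for $\xi_0$. Both inequalities in the definition of $Z$ are therefore equalities, and $\hat x+Z$ and $\hat y+Z$ lie in $\OO$. Let $\Omega=\{h\in\TT_p:\dist(h,Z)<r\}$, where we decrease $r$ so that $\hat x+\Omega$ and $\hat y+\Omega$ lie in $\OO$.

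Write $\pi$ for the projection onto $\TT_p$. Let $x\in\OO$ with $h=\pi(x-\hat x)\in\Omega$, and choose $k\in Z$ with $|h-k|<r$. Use the point $(x,t,\hat y+k,\hat s)$ in the definition of $\ell(\xi_0+h-k)$. By \eqref{constancy},
\[
u(x,t)\le\ell(\xi_0)+v(\hat y,\hat s)+S(t,\hat s)+\alpha|\hat x-\hat y-\xi_0+\pi^\perp(x-\hat x)|^2 .
\]
Similarly, if $y\in\OO$ and $\pi(y-\hat y)\in\Omega$, then
\[
v(y,s)\ge u(\hat x,\hat t)-\ell(\xi_0)-S(\hat t,s)-\alpha|\hat x-\hat y-\xi_0-\pi^\perp(y-\hat y)|^2 .
\]
Equality holds at $(\hat x,\hat t)$ and at $(\hat y,\hat s)$, respectively. The right-hand sides are invariant under $\TT_p$ and have gradient $p$ at these points. The faceted test therefore applies to both functions, and the resulting facets $U$ of $u$ and $V$ of $v$ satisfy $U\cap V=Z$. Theorem~\ref{th:mono}, or the convention $\Lambda_0^\pm=0$ if $p=0$ in case (C), gives
\[
S_t\le\Lambda_p^-(U,\Omega)\le\Lambda_p^+(V,\Omega)\le-S_s .
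\]

\noindent\emph{Case II: $p$ is regular.}
All slopes near $p$ are regular, and the operator is continuous there. The theorem on sums gives matrices $X\le Y$ with
\[
S_t\le F(p,\kk(\nabla^2W(p),X))\le F(p,\kk(\nabla^2W(p),Y))\le-S_s .\qedhere
\]
\end{proof}

\section{Existence of solutions by stability}\label{sec:exist}

\subsection{Stability}

\begin{theorem}[Stability]\label{th:stab}
Let $u_m$ be locally uniformly bounded viscosity subsolutions of \eqref{approx} in $\OO\times(0,T)$, with $\e=\e_m\to0$. Then $\ou=\hls u_m$ satisfies the subsolution conditions of Definition~\ref{def:solution} at every slope $p$, except possibly at $p=0$ in case \textup{(C)}. The analogous statement holds for supersolutions.
\end{theorem}

\begin{proof}
Near a regular slope, $A_\e\to\nabla^2W$ uniformly. In case (C) this is \eqref{S2} with $R=Q$ a vertex. The conventional test follows in the standard way.

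Let $\vp,\hat x,\hat t,p,\Omega,U$ be as in the faceted test for $\ou$. Put $Q=\partial W(p)$ and $\pi=\pi_Q$, and fix $\lambda<\vp_t(\hat x,\hat t)$. By Definition~\ref{def:speed}, it suffices to prove $\Lambda_p^-(U\cap\Omega',\Omega')\ge\lambda$ for every open $\Omega'\Subset\Omega$. We fix $h_0\in U\cap\Omega'$ and verify the hypothesis of Proposition~\ref{pr:corrector}.

Add $|\pi^\perp(x-\hat x)|^2+|t-\hat t|^2$ to $\vp$. Take an open set $\Omega''$ with $\Omega'\Subset\Omega''\Subset\Omega$, and let
\[
\mathcal K=\{(x,t):\pi(x-\hat x)\in\cl{\Omega''},\ |\pi^\perp(x-\hat x)|\le\rho,\ |t-\hat t|\le\rho\}.
\]
For small $\rho>0$ we have $\ou\le\vp$ on $\mathcal K$, with equality exactly on $\mathcal Z=(\hat x+(U\cap\cl{\Omega''}))\times\{\hat t\}$. Pass to a subsequence for which there are $(x_m,t_m)\to(\hat x+h_0,\hat t)$ with $(u_m-\vp)(x_m,t_m)\to0$. Put $\sigma_m=\tau\e_m$, where $\tau$ belongs to the slope $p$. Choose $\delta_m\to0$ such that
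\[
\delta_m\ge\sigma_m,\qquad u_m-\vp\le\delta_m\ \text{ on }\mathcal K,\qquad(u_m-\vp)(x_m,t_m)\ge-\delta_m .
\]
For $h\in\Omega'$ define
\[
w_m(h)=\frac1{\sigma_m}\max_{(x,t)\in\mathcal K}\Bigl[(u_m-\vp)(x,t)+\delta_m-\delta_m^{1/2}\,|\pi(x-\hat x)-h|\Bigr].
\]
Since $w_m(\pi(x_m-\hat x))\ge0$, the support of this sequence contains $h_0$.

Suppose that $w_m(h)>-\delta_m^{-1/4}$, and let $(x_*,t_*)$ be a maximizer. The bracket is then at least $-\delta_m^{3/4}$, so
\[
(u_m-\vp)(x_*,t_*)\ge-\delta_m-\delta_m^{3/4},\qquad|\pi(x_*-\hat x)-h|\le2\delta_m^{1/2}+\delta_m^{1/4}.
\]
By the first inequality and compactness, $\dist((x_*,t_*),\mathcal Z)\to0$ uniformly over all such $h$. By the second, $\dist(h,U\cap\cl{\Omega''})\to0$. Hence the support of $w_m$ lies in $U$. Moreover, $(x_*,t_*)$ is interior to $\mathcal K$ for large $m$.

Let now $(q,X)\in J^{2,+}w_m(h)$ at such a point $h$. The Lipschitz bound on $w_m$ gives $|\sigma_mq|\le\delta_m^{1/2}$. The function
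\[
(x,t)\mapsto(u_m-\vp)(x,t)-\sigma_mw_m\bigl(h+\pi(x-x_*)\bigr)
\]
has a local maximum at $(x_*,t_*)$. Evaluate the derivatives of $\vp$ there, and put $p'=\nabla\vp+\sigma_mq$. The derivatives of $\vp$ are constant on $\mathcal Z$, so $p'\to p$ uniformly, and for large $m$
\begin{equation}\label{tested}
\lambda\le\vp_t\le F\bigl(p',\kk(A_{\e_m}(p'),\nabla^2\vp+\sigma_mX)\bigr).
\end{equation}
Set $a=\sigma_mA_{\e_m}(p')$. The invariance of $\vp$ gives $\pi p'=\sigma_mq$ and $\nabla^2\vp=\pi^\perp\nabla^2\vp\,\pi^\perp$.

In case (T) we have $\nabla^2\vp=0$ and $p'=\e_mq$. By \eqref{ST}, the matrix $a$ is $(\eta_m,C)$-admissible at $q$ with some $\eta_m\to0$, and \eqref{tested} implies \eqref{seq}.

In case (C), $|a-a_Q(q)|\to0$ uniformly by \eqref{S1}. For $p'$ near $p$ and $R\subsetneq Q$ we have $g_{K,R}(p')=g_{Q,R}(p')=\sigma_mg_{Q,R}(q)$, so \eqref{S2} gives \eqref{decayC}. Since $g_{K,Q}(p)>0$, it also gives $|\pi^\perp A_{\e_m}(p')\pi^\perp|\le C\e_m$. By \eqref{weyl},
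\[
\kk(A_{\e_m}(p'),\nabla^2\vp+\sigma_mX)\le\kk(a,X)+C\e_m\one,
\]
and again \eqref{tested} implies \eqref{seq}.

Thus $w_m$ is a lower $\lambda$-sequence in $\Omega'$, and Proposition~\ref{pr:corrector} applies.
\end{proof}

\begin{remark}\label{re:local}
At a slope $p\ne0$ in case (C), the proof uses only \eqref{S1} and \eqref{S2} at $p_0=p$, together with the viscosity inequality for test functions whose gradient is near $p$. The matrices $A_\e$ need not come from anisotropies.
\end{remark}

\subsection{Existence}

We use the following classical facts about \eqref{approx}; see \cite{GGIS,IS,G06}. For bounded uniformly continuous data there is a unique bounded continuous viscosity solution. It lies below every bounded supersolution, and above every bounded subsolution, with correspondingly ordered uniformly continuous data. In case (C), a continuous nondecreasing function of a sub- or supersolution is again one. In that case the condition at points of vanishing gradient concerns only the sign of $\vp_t$, for a restricted class of test functions.

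For $M,R>0$ we define
\[
b_\e(x)=\max_{|p|\le M}\bigl[p\cdot x-R(W_\e(p)-W_\e(0))\bigr],\qquad B(M,R)=\max_{|p|\le M}F(p,R^{-1}\one)\ge0 .
\]
The function $b_\e$ is convex, nonnegative and $M$-Lipschitz. Put $C_1=1+\max_{|p|=1}W(p)$. The locally uniform convergence of $W_\e$ gives
\begin{equation}\label{bbounds}
b_\e(0)\to0,\qquad b_\e(x)\ge M(|x|-C_1R)\quad\text{for small }\e .
\end{equation}
In case (C), $b_\e$ vanishes on a ball around $0$ that does not depend on small $\e$.

\begin{lemma}\label{le:barrier}
The function $b_\e(x)+B(M,R)t$ is a supersolution of \eqref{approx}.
\end{lemma}

\begin{proof}
Let $(p,X)\in J^{2,-}b_\e(x)$. As $B\ge0$, we may assume $p\ne0$ in case (C). Since $p\in\partial b_\e(x)$, it is a maximizer in the definition of $b_\e(x)$. Hence $x=R\nabla W_\e(p)+\omega$, where $q\cdot\omega\le p\cdot\omega$ for all $|q|\le M$.

For $p'=p+s\xi$ put $x'=R\nabla W_\e(p')+\omega$. Maximizing separately the terms with and without $\omega$ in $b_\e(x')$, we find
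\[
b_\e(x')-b_\e(x)-p\cdot(x'-x)\le R\bigl[W_\e(p)-W_\e(p')-\nabla W_\e(p')\cdot(p-p')\bigr].
\]
Let $A=A_\e(p)$. The terms of order $s^2$ give $R\,A\xi\cdot XA\xi\le\xi\cdot A\xi$ for all $\xi$. Therefore $\kk(A,X)\le R^{-1}\one$, which proves the lemma.
\end{proof}

Constants are solutions, so these barriers can be truncated from above before the comparison principle is applied.

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume $c=0$. The solutions $u_\e$ are bounded by $\|u_0\|_\infty$. Take any sequence $\e\to0$, and put $\ou=\hls u_\e$ and $\uu=\hli u_\e$.

\emph{Step 1. Initial data and behavior at infinity.}
Let $\delta>0$. If $u_0\le u_0(x_0)+\delta+b_\e(\cdot-x_0)$ for small $\e$, then Lemma~\ref{le:barrier} and \eqref{bbounds} give
\[
\ou(x_0,t)\le u_0(x_0)+\delta+B(M,R)t .
\]
By \eqref{bbounds}, the assumption holds for every $x_0$ if $R$ is small and $M$ is large. Hence $\ou(\cdot,0)\le u_0$. It also holds for $M=\delta$ and $R=1/\delta$ if $|x_0|$ is large, and $B(\delta,1/\delta)\to0$ as $\delta\to0$. Together with the symmetric bounds for $\uu$, this shows that $\ou=\uu=u_0$ at $t=0$. It also shows that both functions vanish as $|x|\to\infty$, uniformly for bounded $t$.

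\emph{Step 2. The slope $p=0$ in case \textup{(C)}.}
Here test functions depend only on $t$. Suppose that $\ou\le\vp(t)$ on $\cl{B_\rho(\hat x)}\times[\hat t-\rho,\hat t+\rho]$, with equality at $(\hat x,\hat t)$, and that $\vp'(\hat t)>0$. Fix $M,R$ such that $b_\e\ge2\|u_0\|_\infty+1$ outside $B_\rho(0)$ for small $\e$. Choose $t_0\in(\hat t-\rho,\hat t)$ and a number $\gamma$ with
\[
B(M,R)(\hat t-t_0)<1,\qquad\vp(t_0)<\gamma<\vp(\hat t).
\]
For small $\e$ we have $u_\e(\cdot,t_0)\le\gamma$ on $\cl{B_\rho(\hat x)}$. By comparison,
\[
u_\e(x,t)\le\gamma+\bigl(b_\e(x-\hat x)+B(M,R)(t-t_0)-1\bigr)_+\qquad\text{for }t\ge t_0 .
\]
Thus $\ou(\hat x,\hat t)\le\gamma$, a contradiction. So $\vp'(\hat t)\le0=\Lambda_0^-$.

\emph{Step 3. Conclusion.}
By Theorem~\ref{th:stab} and Step~2, $\ou$ is a subsolution and $\uu$ is a supersolution. Apply Theorem~\ref{th:comp} to $\ou$ and $\uu+\delta$ on large balls, and let $\delta\to0$. This gives $\ou=\uu=:u$. Hence $u$ is a solution in the required class, and the convergence is locally uniform.

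The same use of Theorem~\ref{th:comp} gives uniqueness and preservation of order. Uniqueness implies that the whole family $u_\e$ converges. The equation is invariant under translations and the addition of constants, which yields nonexpansiveness and the preservation of moduli of continuity. In case (C), commutation with nondecreasing functions is inherited from \eqref{approx}.
\end{proof}

\section{Dependence on the smoothing}\label{sec:rigid}

\subsection{Functions of the mean curvature}

\begin{proposition}\label{pr:trace}
In case \textup{(C)}, let $f=g(\nu,\kappa_1+\dots+\kappa_{n-1})$. Then all the smoothings of Examples~\ref{ex:power} and~\ref{ex:conv} give the same flow.
\end{proposition}

\begin{proof}
The proofs of Theorems~\ref{th:mono} and~\ref{th:comp} use the profile only through Lemma~\ref{le:classical}. It therefore suffices to prove that lemma when $w$ and $v$ belong to two different profiles, $\nabla^2\Phi$ and $\nabla^2\Phi'$. In the examples $\Phi$ and $\Phi'$ are smooth and convex, and each differs from $h_Q$ by a bounded function. Convexity gives
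\begin{equation}\label{almostmono}
(\nabla\Phi(q)-\nabla\Phi'(q'))\cdot(q-q')\ge-2\|\Phi-\Phi'\|_\infty .
\end{equation}

Suppose that $\lambda>\mu$. Then there are $\alpha>\beta$ such that $\divo\nabla\Phi(\nabla w)\ge\alpha$ and $\divo\nabla\Phi'(\nabla v)\le\beta$ in the viscosity sense. Let $N\Subset\Omega$ be an open neighborhood of the intersection of the supports, and define
\[
w_j(x)=\max_{y\in\cl N}\,[w(y)-j|x-y|^2],\qquad v_j(x)=\min_{y\in\cl N}\,[v(y)+j|x-y|^2].
\]
Put $\phi_j=(w_j-v_j+\delta j)_+$. Near the support of $\phi_j$, for large $j$, both optimal points $y$ lie within $\sqrt{2\delta}$ of $x$. For a small fixed $\delta>0$, these points and $x$ therefore lie in $N$.

Near the support of $\phi_j$, the semiconvex function $w_j$ and the semiconcave function $v_j$ thus satisfy the same inequalities as $w$ and $v$ almost everywhere. By mollification and Fatou's lemma they satisfy them in distributions. Testing with $\phi_j$ and using \eqref{almostmono}, we get
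\[
(\alpha-\beta)\int\phi_j\le2\|\Phi-\Phi'\|_\infty|N| .
\]
However, $\phi_j\ge\delta j/2-C$ on a fixed ball around a common point of the two supports. This is a contradiction for large $j$.
\end{proof}

Adding $\e|p|$ to $W_\e$ does not change the profile, and makes $\{W_\e\le1\}$ strictly convex. By the stability theorem of \cite{GP18}, the common flow in Proposition~\ref{pr:trace} is therefore the one of Giga and Po\v{z}\'ar, for data that are constant outside a compact set.

\subsection{The speed of a rectangular facet}

Let $f$ be as in Theorem~\ref{th:rigid}, let $K=[-1,1]^n$ and $c_z=1+sz_1z_2$, and put $d=n-1$. We consider the top face $Q=\partial W(e_n)$, for which $\TT_Q=\R^d$. Up to an affine function, its potential is
\[
\Phi_s(q)=\sum_{i=1}^d\log\cosh q_i+\log(1+s\tanh q_1\tanh q_2).
\]
Let $G_s$ be the corresponding cell operator at $p=e_n$. Thus $G_s[\psi]$ is $f$ evaluated on the eigenvalues of the Jacobian matrix of $\zeta=\nabla\Phi_s(\nabla\psi)$.

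For $\kappa\in\R^d$ with nonzero entries, let $y_i=\kappa_ix_i$ and
\[
P_\kappa=\{x\in\R^d:|y_i|\le1\text{ for all }i\},\qquad\psi_\kappa(x)=\sum_{i=1}^d\frac1{\kappa_i}\int_0^{y_i}\operatorname{artanh}r\,dr .
\]
The function $\psi_\kappa$ is continuous on the box $P_\kappa$. For $s=0$ it gives $\zeta=y$, so $G_0[\psi_\kappa]=f(\kappa)$.

The map $\Sigma(\kappa_1,\kappa_2)=(\kappa_1+\kappa_2,\kappa_1\kappa_2)$ is a diffeomorphism of $\{\kappa_1>\kappa_2\}$ onto its image. For fixed $\kappa_3,\dots,\kappa_d$ we can thus write $f=\tilde f\circ\Sigma$ there, with $\tilde f\in C^2$ and $\nabla\tilde f\ne0$.

\begin{lemma}\label{le:expansion}
Let $\kappa$ have nonzero entries, with $\kappa_1>\kappa_2$. There are a nonzero vector $\mathbf e\perp\nabla\tilde f$ and polynomials $\eta_1,\eta_2$ in $(y_1,y_2)$ such that, uniformly in the interior of $P_\kappa$,
\[
G_s[\psi_\kappa+s\eta_1+s^2\eta_2]=f(\kappa)+\frac{s^2}{18}\,\mathbf e\cdot\nabla^2\tilde f\,\mathbf e+o(s^2)\qquad\text{as }s\to0.
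\]
The derivatives of $\tilde f$ are taken at $\Sigma(\kappa_1,\kappa_2)$.
\end{lemma}

\begin{proof}
Let $f_i$ be the partial derivatives of $f$ at $\kappa$. Choose $b$ so that the numbers $\omega_i=\kappa_i(1+b\kappa_i)$ satisfy $f_1\omega_1+f_2\omega_2=0$. Since $\kappa_1\ne\kappa_2$, the vector $\omega=(\omega_1,\omega_2)$ is not zero. Put $\eta_1=by_1y_2$ and $\eta=s\eta_1+s^2\eta_2$, and write $\partial_i=\partial/\partial y_i$.

For $\psi=\psi_\kappa+\eta$ we have $\zeta_i=y_i$ if $i\ge3$. For $\{i,j\}=\{1,2\}$,
\[
\zeta_i=t_i+\frac{s(1-t_i^2)t_j}{1+st_1t_2},\qquad t_i=\frac{y_i+\tanh(\kappa_i\partial_i\eta)}{1+y_i\tanh(\kappa_i\partial_i\eta)} .
\]
For small $s$ these functions are smooth in $(s,y_1,y_2)$ up to the boundary of the square $[-1,1]^2$, and $\zeta_i=\pm1$ where $y_i=\pm1$. In $C^1$ of the square,
\[
\zeta_i=y_i+s(1+b\kappa_i)(1-y_i^2)y_j+s^2\bigl[\kappa_i(1-y_i^2)\partial_i\eta_2+r_i(y)\bigr]+O(s^3),
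\]
where the polynomials $r_i$ do not depend on $\eta_2$. The trace $H$ and the determinant $J$ of $\partial(\zeta_1,\zeta_2)/\partial(x_1,x_2)$ therefore satisfy
\[
(H,J)=\Sigma(\kappa_1,\kappa_2)+s\,y_1y_2\,\mathbf e+s^2\mathbf r(y)+O(s^3),\qquad\mathbf e=-2\,D\Sigma\,\omega,
\]
with a polynomial $\mathbf r$. By the choice of $b$, the vector $\mathbf e$ is nonzero and orthogonal to $\nabla\tilde f$.

For small $s$, the map $(\zeta_1,\zeta_2)$ is a diffeomorphism of the square that preserves each side. The means of $H$ and $J$ over the square are thus exactly $\kappa_1+\kappa_2$ and $\kappa_1\kappa_2$. Hence $\mathbf r$ has mean zero. Now
\[
G_s[\psi]=\tilde f(H,J)=f(\kappa)+s^2\Bigl[\nabla\tilde f\cdot\mathbf r+\tfrac12y_1^2y_2^2\;\mathbf e\cdot\nabla^2\tilde f\,\mathbf e\Bigr]+o(s^2).
\]
The bracket has mean $\frac1{18}\mathbf e\cdot\nabla^2\tilde f\,\mathbf e$. It is the sum of a polynomial independent of $\eta_2$ and
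\[
\mathcal L\eta_2=\sum_{i=1,2}f_i\kappa_i^2\,\partial_i\bigl((1-y_i^2)\partial_i\eta_2\bigr).
\]
Products of Legendre polynomials are eigenfunctions of $\mathcal L$, and only the constant has eigenvalue zero. So every polynomial of mean zero is the image of a polynomial, and we can choose $\eta_2$ to make the bracket constant.
\end{proof}

\begin{lemma}\label{le:differ}
If $\mathbf e\cdot\nabla^2\tilde f\,\mathbf e\ne0$ in Lemma~\ref{le:expansion}, then for all small $s\ne0$ the flows with parameters $s$ and $0$ are different.
\end{lemma}

\begin{proof}
Fix a small $s\ne0$. We choose two boxes $P,P'$, functions $\psi,\psi'$ on them, and cell operators $\{G,G'\}=\{G_s,G_0\}$ as follows, with $\delta>0$ small.
\begin{itemize}
\item If $\mathbf e\cdot\nabla^2\tilde f\,\mathbf e>0$, let $\psi$ be the function of Lemma~\ref{le:expansion} with $G=G_s$, and let $\psi'=\psi_{\kappa+\delta\one}$.
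\item Otherwise, let $\psi=\psi_{\kappa-\delta\one}$ with $G=G_0$, and let $\psi'$ be the function of Lemma~\ref{le:expansion}.
\end{itemize}
In either case there are constants with $G[\psi]\ge\lambda>\lambda'>\mu'>\mu\ge G'[\psi']$. Split the coordinates of $\R^d$ as $(x_+,x_-)$ according to the sign of $\kappa_i$, and write $P=P_+\times P_-$ and $P'=P_+'\times P_-'$. One of the two groups may be empty. In both cases
\[
P_+'\subset\interior P_+,\qquad P_-\subset\interior P_-' .
\]
For small $\theta>0$ let $\OO=\interior(P_+\times P_-')\times(-\theta,\theta)\subset\Rn$, and define
\[
w=x_n-x_n^2-\theta\dist(x_-,P_-)+\lambda't,\qquad w'=x_n+x_n^2+\theta\dist(x_+,P_+')+\mu't .
\]

We claim that $w$ is a subsolution in $\OO\times(0,\infty)$ for the profile of $G$. Extend $\psi$ by $-\infty$ where $x_-\notin P_-$. At points with $x_-\in\partial P_-$, its inward slope is $+\infty$, so it has no superjets. Thus $\psi$ is a lower $\lambda$-corrector in $\{x_+\in\interior P_+\}$. The functions
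\[
w_\e=x_n-x_n^2+\max_{k\in P_-}\bigl[\e\psi(x_+,k)-\theta|x_--k|\bigr]+\lambda't
\]
converge uniformly to $w$. Put $A_\e(p)=\e^{-1}a_Q(p/\e)$. If a test function touches $w_\e$ from above with spatial jet $(p,X)$, then $(\pi_Qp/\e,\pi_QX\pi_Q/\e)$ is a superjet of $\psi$. For small $\theta$ and $|p-e_n|<4\theta$ it follows that
\[
F(p,\kk(A_\e(p),X))\ge|p|\lambda\ge\lambda' .
\]
By \eqref{compat} and \eqref{decayC}, these matrices $A_\e$ satisfy \eqref{S1} and \eqref{S2}, with $\tau=1$, at every $p_0$ near $e_n$. All test functions for $w$ have $|p-e_n|\le3\theta$. The claim now follows from Theorem~\ref{th:stab} and Remark~\ref{re:local}. In the same way, $w'$ is a supersolution for the profile of $G'$.

At $t=0$ we have $w\le w'$ on $\cl\OO$, with strict inequality on $\partial\OO$. Take $u_0\in C_0(\Rn)$ equal to $\frac12(w+w')(\cdot,0)$ on $\cl\OO$. Let $u$ and $u'$ be the solutions with data $u_0$ for the two profiles. By continuity, $w\le u$ and $u'\le w'$ on $\partial\OO$ for a short time. Theorem~\ref{th:comp} then gives
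\[
u(0,t)\ge\lambda't>\mu't\ge u'(0,t)
\]
for small $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Proposition~\ref{pr:trace} shows that (a) implies (b), and (c) is a special case of (b).

Assume (c). By Lemma~\ref{le:differ}, the level curves of $\tilde f$ have zero curvature at $\Sigma(\kappa_1,\kappa_2)$ whenever $\kappa_1>\kappa_2$ and all $\kappa_i\ne0$. By continuity the last restriction can be dropped.

Fix $\kappa_3,\dots,\kappa_d$. Each level curve of $f$ in the $(\kappa_1,\kappa_2)$-plane is an entire graph with slope in $[-C,-1/C]$. Its part in $\{\kappa_1>\kappa_2\}$ is connected, and $\Sigma$ maps it into a line. So $\alpha(\kappa_1+\kappa_2)+\beta\kappa_1\kappa_2$ is constant along it, for some $(\alpha,\beta)\ne0$. As $\kappa_1\to\infty$ along the curve, $|\kappa_1\kappa_2|$ grows quadratically, while $\kappa_1+\kappa_2=O(\kappa_1)$. Hence $\beta=0$, which means that $\partial_1f=\partial_2f$ on $\{\kappa_1>\kappa_2\}$. By symmetry and continuity all partial derivatives of $f$ coincide on $\R^{n-1}$. This is (a).
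\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALWX} B. Andrews, Y. Lei, Y. Wei, C. Xiong, \emph{Anisotropic curvature measures and volume preserving flows}, arXiv:2108.02049.
\bibitem{AG} S. Angenent, M. E. Gurtin, \emph{Multiphase thermomechanics with interfacial structure 2}, Arch. Rational Mech. Anal. 108 (1989), 323--391.
\bibitem{BNP} G. Bellettini, M. Novaga, M. Paolini, \emph{Facet-breaking for three-dimensional crystals evolving by mean curvature}, Interfaces Free Bound. 1 (1999), 39--55.
\bibitem{CSW} L. A. Caffarelli, P. E. Souganidis, L. Wang, \emph{Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media}, Comm. Pure Appl. Math. 58 (2005), 319--361.
\bibitem{CMNP1} A. Chambolle, M. Morini, M. Novaga, M. Ponsiglione, \emph{Existence and uniqueness for anisotropic and crystalline mean curvature flows}, J. Amer. Math. Soc. 32 (2019), 779--824.
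\bibitem{CMNP2} A. Chambolle, M. Morini, M. Novaga, M. Ponsiglione, \emph{Generalized crystalline evolutions as limits of flows with smooth anisotropies}, Anal. PDE 12 (2019), 789--813.
\bibitem{CMP} A. Chambolle, M. Morini, M. Ponsiglione, \emph{Existence and uniqueness for a crystalline mean curvature flow}, Comm. Pure Appl. Math. 70 (2017), 1084--1114.
\bibitem{CGG} Y. G. Chen, Y. Giga, S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991), 749--786.
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{E} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 359--375.
\bibitem{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991), 635--681.
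\bibitem{GG98} M.-H. Giga, Y. Giga, \emph{Evolving graphs by singular weighted curvature}, Arch. Rational Mech. Anal. 141 (1998), 117--198.
\bibitem{GG01} M.-H. Giga, Y. Giga, \emph{Generalized motion by nonlocal curvature in the plane}, Arch. Ration. Mech. Anal. 159 (2001), 295--333.
\bibitem{GGP} M.-H. Giga, Y. Giga, N. Po\v{z}\'ar, \emph{Periodic total variation flow of non-divergence type in $\Rn$}, J. Math. Pures Appl. 102 (2014), 203--233; arXiv:1302.0618.
\bibitem{GGP2} M.-H. Giga, Y. Giga, N. Po\v{z}\'ar, \emph{Anisotropic total variation flow of non-divergence type on a higher dimensional torus}, Adv. Math. Sci. Appl. 23 (2013), 235--266.
\bibitem{G06} Y. Giga, \emph{Surface Evolution Equations: A Level Set Approach}, Birkh\"auser, 2006.
\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii, M.-H. Sato, \emph{Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains}, Indiana Univ. Math. J. 40 (1991), 443--470.
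\bibitem{GP16} Y. Giga, N. Po\v{z}\'ar, \emph{A level set crystalline mean curvature flow of surfaces}, Adv. Differential Equations 21 (2016), 631--698.
\bibitem{GP18} Y. Giga, N. Po\v{z}\'ar, \emph{Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to crystalline mean curvature flow}, Comm. Pure Appl. Math. 71 (2018), 1461--1491.
\bibitem{GP20} Y. Giga, N. Po\v{z}\'ar, \emph{Viscosity solutions for the crystalline mean curvature flow with a nonuniform driving force term}, SN Partial Differ. Equ. Appl. 1 (2020).
\bibitem{GP22} Y. Giga, N. Po\v{z}\'ar, \emph{Motion by crystalline-like mean curvature: a survey}, arXiv:2112.05294.
\bibitem{Giusti} E. Giusti, \emph{On the equation of surfaces of prescribed mean curvature}, Invent. Math. 46 (1978), 111--137.
\bibitem{IS} H. Ishii, P. E. Souganidis, \emph{Generalized motion of noncompact hypersurfaces with velocity having arbitrary growth on the curvature tensor}, Tohoku Math. J. 47 (1995), 227--250.
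\bibitem{LL} J.-M. Lasry, P.-L. Lions, \emph{Nonlinear elliptic equations with singular boundary conditions and stochastic control with state constraints}, Math. Ann. 283 (1989), 583--630.
\bibitem{M} M. Miranda, \emph{Superficie minime illimitate}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 4 (1977), 313--322.
\bibitem{S} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{T} J. E. Taylor, \emph{Constructions and conjectures in crystalline nondifferential geometry}, in: Differential Geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991, 321--336.
\bibitem{UY} T. K. Ushijima, H. Yagisita, \emph{Convergence of a three-dimensional crystalline motion to Gauss curvature flow}, Japan J. Indust. Appl. Math. 22 (2005), 443--459.
\bibitem{WX} Y. Wei, C. Xiong, \emph{A fully nonlinear locally constrained anisotropic curvature flow}, arXiv:2103.16088.
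\end{thebibliography}

\end{document}
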